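# Computing Nearly Optimal Euclidean Spanners

Claude

*Autonomous unpublished manuscript*

**Abstract.** The edge count and total weight of the greedy spanner are asymptotically optimal in the worst case. On a given point set, however, they can exceed the optimum by a factor polynomial in $1/(t-1)$. No polynomial-time algorithm was known that approximates the best $t$-spanner of a point set within a factor independent of $t$, even in the plane.

For any fixed $t>1$, $\varepsilon>0$ and dimension $d$, we compute a $t$-spanner of $n$ points in $\mathbb R^d$ that has at most $(1+\varepsilon)n$ more edges than the sparsest one, in $O(n\log n)$ time and linear space. This is a $(2+\varepsilon)$-approximation with no loss in dilation. If the dilation may grow to $t+\varepsilon$, we obtain approximation schemes for both measures: the number of edges in $O(n\log n)$ time and the total weight in $O(n^2\log n)$ time.

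## 1 Introduction

A graph on a set of points is a *$t$-spanner* if any two points are joined by a path at most $t$ times as long as their distance. Spanners go back to Chew [12] and to Peleg and Schäffer [23], and they stand in for the complete graph in network design and in many geometric algorithms [22]. The cost of a spanner is usually measured by its number of edges or by its total weight.

By both measures the standard of comparison is the greedy spanner [2]. For fixed $t$ and $d$ it has $O(n)$ edges and weight proportional to that of a minimum spanning tree. The dependence of these bounds on $t$ is essentially optimal in the worst case [19], and it beats the other common constructions in experiments [15]. For this reason much effort has gone into computing it. Bose et al. [8] did so in $O(n^2\log n)$ time, and Alewijnse et al. [1] in $O(n^2\log^2 n)$ time and linear space.

What one really wants is a spanner that is nearly as cheap as possible for the points at hand. Finding the cheapest one is NP-hard for both measures [16, 10], and the greedy spanner is not a good approximation. Le, Solomon, Than, Tóth and Zhang [20] found planar point sets on which it has $\Omega((t-1)^{-1/2})$ times the optimal number of edges, and similar examples for the weight. They asked two questions. Is there a polynomial-time algorithm whose approximation ratio, for either measure, does not depend on $t$ (their Question 1.1)? Is there one if $t-1$ may grow by a factor that does not depend on $t$ (their Question 1.2)? Their algorithm is the best known. It has a constant ratio for both measures, but it multiplies $t-1$ by $2^{O(\log^*(d/(t-1)))}$. They also observe that Arora's technique [3] does not seem able to control cost and dilation together. Related approximation results concern graphs with unit edge lengths [14, 25].

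We prove the following for every fixed $t$, $d$ and $\varepsilon$. Costs are compared with those of the best $t$-spanner.

- A $t$-spanner with at most $2+\varepsilon$ times the optimal number of edges can be computed in $O(n\log n)$ time and linear space (Theorem 10). The excess is at most $(1+\varepsilon)n$ edges, so the ratio is close to $1$ when the optimum has large average degree.
- A $(t+\varepsilon)$-spanner with at most $1+\varepsilon$ times the optimal number of edges can be computed within the same bounds (Theorem 11).
- A $(t+\varepsilon)$-spanner with at most $1+\varepsilon$ times the optimal weight can be computed in $O(n^2\log n)$ time (Theorem 16).

For fixed $t$ and $d$, this answers the first question for the number of edges. It answers the second for both measures, with both factors arbitrarily close to $1$. Our hidden constants grow like a tower of exponentials in the parameters, and we treat the two measures separately. The algorithm of [20] takes $(t-1)^{-O(d)}n\log^2n$ time and handles both measures with one spanner, so it keeps these two advantages.

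Our method has two parts. A framework cuts a shifted quadtree into regions, and pays directly for the few pairs of points that interact with the cuts. A subroutine then solves each region almost optimally. The difficulty is that a path between two points of a region may cross a small hole of that region, and the hole may contain arbitrarily many points. When the dilation must be exact, a hole cannot be rounded, however small it is. We show that one extra edge per point makes holes unnecessary. The directions in which points surround a hole must repeat from one scale to another, and a repetition provides a shortcut past the hole. For the weight we choose the holes so that each region has bounded treewidth.

Several ingredients are borrowed. Shifted quadtrees come from Arora [3], the deterministic shifts from Chan [11], and regions with one hole from Arya et al. [4]. Searching inside a light spanner is due to Rao and Smith [24], and splitting off dense parts to Bartal, Gottlieb and Krauthgamer [5]. Our treewidth bound resembles the separator theorem for $c$-packed graphs [13], and our shortcuts play a role similar to the helper edges of [20].

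Section 2 fixes notation and recalls known results. Section 3 proves the geometric properties behind the algorithms. Section 4 treats the number of edges, and Section 5 the weight.

## 2 Notation and preliminaries

Let $V$ be a set of $n\ge2$ points in $\mathbb R^d$. The dimension $d$, the dilation $t>1$ and the accuracy $\varepsilon\in(0,1]$ are constants. We use the real RAM with square roots, logarithms and the floor function.

We write $|uv|$ for the Euclidean distance, $w(E)$ for the total length of an edge set $E$, and $\delta_E$ for the distance in the graph with these edges. A *$t$-path* from $u$ to $v$ is a path of length at most $t|uv|$. Let $\mathrm{size}^*(t)$ and $\mathrm{weight}^*(t)$ be the least number of edges and the least weight of a $t$-spanner of $V$. They are at least $n-1$ and $w(\mathrm{MST})$ respectively.

We use the well-separated pair decomposition (WSPD) in the following form. Put $\sigma=(t-1)/(4t)$.

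**Fact 1** ([9]; for packing see [22, Lemma 11.3.4]). *In $O(n\log n)$ time and $O(n)$ space one can compute $m=O(n)$ pairs $\{A_i,B_i\}$ of subsets of $V$, and segments $e_i=a_ib_i$ with $a_i\in A_i$ and $b_i\in B_i$, with these properties.*

- *Any two distinct points of $V$ are in exactly one pair, one on each side.*
- *The sets $A_i$ and $B_i$ have diameter at most $\sigma|e_i|$.*
- *(Packing.) For every constant $k$, a ball of radius $kL$ contains $a_i$ for $O(1)$ indices $i$ with $L\le|e_i|\le2L$.*

The greedy $(1+\eta)$-spanner inspects the pairs of points by increasing distance, and joins a pair if it has no $(1+\eta)$-path yet.

**Fact 2** ([8, 21, 22]). *For constant $\eta>0$, the greedy $(1+\eta)$-spanner can be computed in $O(n^2\log n)$ time. It has $O(n)$ edges and weight $O(w(\mathrm{MST}))$. (Packing.) For every constant $k$, only $O(1)$ of its edges of length at least $L$ have an endpoint in a given ball of radius $kL$.*

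A *segment* $e=ab$ is a pair of distinct points of $V$, of which $a$ is called the *anchor*. Its *range* is the closed ball of radius $2t|e|$ around $a$.

Let $\Lambda\ge2t+\sqrt d$ be a large odd constant, to be chosen later. Scale and translate $V$ so that it lies within distance $1/(100t\Lambda)$ of the point with all coordinates $1/(2\Lambda)$. For a *shift* $j\in\{0,\dots,\Lambda-1\}$, the *cubes* of side $2^{-i}$, for $i\ge0$, are the products of intervals
$$[\,j/\Lambda+k2^{-i},\ j/\Lambda+(k+1)2^{-i}),\qquad k\in\mathbb Z.$$
We write $s(Q)$ for the side of $Q$. For every shift, one cube of side $1$, the *root*, contains all ranges. Also $\Lambda|e|<1$ for every segment $e$. The compressed quadtree of $V$ on these cubes has size $O(n)$ and can be built in $O(n\log n)$ time [17].

Our algorithms *mark* the root and finitely many other cubes that contain points of $V$. The *holes* of a marked cube $Q$ are the maximal marked cubes strictly inside it. The *region* of $Q$ consists of the points of $V$ that lie in $Q$ but in none of its holes. A segment $e$ is

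- *split* if its range is not contained in a cube of side at most $\Lambda|e|$;
- *close* if its range meets a marked cube whose side lies in $[\,|e|/\Lambda,\ \Lambda|e|\,]$;
- *regular* if it is neither split nor close.

The *home* of a segment is the smallest marked cube that contains both its endpoints.

## 3 Properties of routes and marked quadtrees

We first give a way to certify dilation. Given an edge set $E$, a *route* is a sequence of points of $V$ in which each step is either an edge of $E$ or a *jump* between two arbitrary points. Its *$T$-cost* is the total length of its edges plus $T$ times the total length of its jumps. A pair $(u,v)$ is *$T$-covered* if some route from $u$ to $v$ contains an edge and has $T$-cost at most $T|uv|$.

**Observation 3.** *If every pair of distinct points is $T$-covered, then $E$ is a $T$-spanner.*

*Proof.* Use induction on $|uv|$. The route for $(u,v)$ contains an edge, so each of its jumps is shorter than $|uv|$ and can be replaced by a $T$-path. ∎

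**Observation 4.** *Let $u\in A_i$ and $v\in B_i$. Then $|e_i|/2\le|uv|\le3|e_i|/2$, and the ball of radius $t|uv|$ around $u$ lies in the range of $e_i$. If $e_i\in E$, then $(u,v)$ is $T$-covered for every $T\ge t$.*

*Proof.* The first two claims follow from $\sigma<1/4$. For the last, jump to $a_i$, follow $e_i$ and jump to $v$. Since $T(1-4\sigma)=T/t\ge1$, this costs at most $(1+2\sigma T)|e_i|\le T(1-2\sigma)|e_i|\le T|uv|$. ∎

The next two lemmas show that most segments are regular, and that a regular segment sees only tiny holes.

**Lemma 5.** *Given segments with nonnegative weights, there is a shift for which the split segments carry at most a fraction $d(8t+1)/\Lambda$ of the total weight.*

*Proof.* Fix $e$, and let $2^{-i}$ be the largest power of two that is at most $\Lambda|e|$. Consider, on one axis, the boundaries of the cubes of this side. As $\Lambda$ is odd, the boundaries of all shifts together form a progression with difference $2^{-i}/\Lambda>|e|/2$, and each belongs to exactly one shift. The range projects to an interval of length $4t|e|$, which contains at most $8t+1$ of them. So $e$ is split for at most $d(8t+1)$ shifts, and the lemma follows by averaging. ∎

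**Lemma 6.** *Let $e$ be regular with home $Q$. Then $s(Q)>\Lambda|e|$, the range of $e$ lies in $Q$, and every hole of $Q$ that meets the range has side less than $|e|/\Lambda$.*

*Among the segments of Fact 1 or the edges of Fact 2, each marked cube $Q'$ makes $O(1)$ segments close, each of length at most $\Lambda s(Q')$. The root makes none close.*

*Proof.* A marked cube that meets the range has side less than $|e|/\Lambda$ or more than $\Lambda|e|$. In the first case it cannot contain both endpoints. In the second case it contains the whole range, because $e$ is not split. So $Q$ is of the second kind and its holes are not.

A segment made close by $Q'$ has length between $s(Q')/\Lambda$ and $\Lambda s(Q')$, and its anchor is within $2t\Lambda s(Q')$ of $Q'$. Packing bounds the number of such segments. The root has side $1>\Lambda|e|$. ∎

We now come to the lemma that makes exact dilation possible. Put
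$$g=\frac{t-1}{t+1},\qquad \beta=\frac{3t+1}{t-1},\qquad R=2^\Lambda,$$
and assume $R\ge\beta$. For an *offset* $o\in\{0,\dots,\Lambda-1\}$, the *bands* are the intervals $[2^oR^k,2^oR^{k+1})$ with $k\in\mathbb Z$. Given a center $c$, we write $\rho(p)=|pc|$, and we say that $p$ lies in the band that contains $\rho(p)$.

**Lemma 7.** *Let $h>0$, and let $S'\subseteq V$ be a set of points with $\rho(p)\ge2h/g$. In $O(|S'|\log|S'|)$ time we can find $O(1)$ bands, called leading, and a set of at most $|S'|+O(1)$ edges with the following property. If $v\in S'$ lies in a band that is not leading, then these edges $t$-cover $(u,v)$ whenever*

*(a) $u\in V$ and $\rho(u)\le\rho(v)/\beta$; or*

*(b) $u\in S'\setminus\{v\}$ lies in the same band as $v$, and $\rho(u)+\rho(v)\le t|uv|+2h$.*

*Proof.* Partition the space around $c$ into $O(1)$ cones of angular diameter at most $g/(4R)$. The *type* of a band that contains points of $S'$ consists of the parity of its index $k$ and the set of cones that these points occupy. There are $O(1)$ types. The lowest band of each type is leading.

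In each leading band, choose one point of $S'$ in every occupied cone and call it a *hub*. Join all hubs of the same band pairwise. Every point $p\in S'$ in a band that is not leading gets one edge, to the hub in its own cone in the leading band of its type. That band is at least two bands lower, so this hub is at distance at most $\rho(p)/R$ from $c$. Let $y$ be the hub of $v$.

In case (a), jump from $u$ to $y$ and follow the edge $yv$. Both $\rho(u)$ and $\rho(y)$ are at most $\rho(v)/\beta$. So the $t$-cost is at most
$$\Big(1+\frac{2t+1}{\beta}\Big)\rho(v)=t\Big(1-\frac1\beta\Big)\rho(v)\le t|uv|.$$

In case (b), let $x$ be the hub of $u$. The hubs $x$ and $y$ lie in the same leading band, so they are equal or adjacent. We show that $u,x,y,v$ is a $t$-path. Let $\mu=\min(\rho(x),\rho(y))$, so that $\rho(x),\rho(y)\le R\mu$. Let $\varphi$ be the angle at $c$ between $u$ and $v$.

Move $x$ onto the segment $cu$ and $y$ onto the segment $cv$, keeping their distances to $c$. Each moves by at most $g\mu/4$, so the length of the path changes by at most $g\mu$. Then slide both along these segments to distance $\mu$ from $c$. By the triangle inequality this does not shorten the path. The original path therefore has length at most
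$$\rho(u)+\rho(v)-2\mu\big(1-\sin(\varphi/2)\big)+g\mu .$$

If $\sin(\varphi/2)\le1-g$, this is at most $t|uv|+2h-g\mu$. That is at most $t|uv|$, because $\mu\ge2h/g$.

Otherwise the law of cosines gives $|uv|\ge(\rho(u)+\rho(v))\sin(\varphi/2)\ge(1-g)(\rho(u)+\rho(v))$. As $\mu\le\rho(v)$, the length is at most
$$(1+g)(\rho(u)+\rho(v))\le\frac{1+g}{1-g}\,|uv|=t|uv|.$$
∎

## 4 Algorithm

To minimize the number of edges, we mark cubes so that every region contains few points. Let $M\ge2$ be an integer.

**Lemma 8.** *In $O(n\log n)$ time and $O(n)$ space we can mark the root and at most $(2^d+2)n/M$ other cubes so that every region has at most $2^dM$ points, and every marked cube is of one of two kinds. A branching cube has all its nonempty children marked. A plain cube has at most one hole.*

*Proof.* Traverse the compressed quadtree bottom-up. *Select* a cube if it contains at least $M$ points that lie in no smaller selected cube. At most $n/M$ cubes are selected, and each has fewer than $2^dM$ such points. Call a cube branching if it is the smallest cube containing some two disjoint selected cubes. There are at most $n/M$ of these.

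Mark the root, the selected cubes, the branching cubes and the nonempty children of the branching cubes. The points of a region all have the same smallest selected cube, or none, which bounds the size of the region.

Let $Q$ be marked but not branching. A child of a branching cube cannot be a hole of $Q$, so every hole of $Q$ contains a selected cube. If $Q$ had two holes, some branching cube strictly inside $Q$ would contain both. This contradicts their maximality. ∎

By Lemma 6, the home of a regular segment is plain. For a plain cube $Q$ we write $S$ for its region. If $Q$ has a hole, we write $h$ for the diameter of the hole and fix a point $c\in V$ in it.

A pair $(u,v)$ of points of $V\cap Q$ is *local* for $Q$ if the ball of radius $t|uv|$ around $u$ lies in $Q$, and either no hole of $Q$ meets this ball or $|uc|+|cv|>t|uv|+2h$.

Every vertex $x$ of a $t$-path from $u$ to $v$ satisfies $|ux|+|xv|\le t|uv|$. So $x$ lies in the ball, and if $x$ lay in the hole we would have $|uc|+|cv|\le t|uv|+2h$. Hence *every $t$-path of a local pair has all its vertices in $S$*, including $u$ and $v$.

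Let $J_i=[\,|e_i|/(4\beta),\ 2t|e_i|\,]$. We say that $e_i$ *straddles* if $J_i$ contains the endpoint of a band. We require $\Lambda\ge8\beta\sqrt d/g$, which implies $R\ge\beta$.

**Algorithm** SparseSpanner$(V,t)$

1. Compute the WSPD. Choose the shift with the fewest split segments $e_i$ and the offset with the fewest straddling ones. Mark cubes by Lemma 8.
2. Let $E$ be the set of all $e_i$ that are split, close or straddling.
3. For every plain cube $Q$, find by exhaustive search a smallest edge set on $S$ that gives all local pairs a $t$-path. Add it to $E$.
4. For every plain cube $Q$ with a hole, apply Lemma 7 to $c$, $h$ and $S'=\{p\in S:|pc|\ge2h/g\}$, and add the resulting edges to $E$. Also add every regular $e_i$ with home $Q$ whose range meets the hole and for which $J_i$ meets a leading band.
5. Return $E$.

We first prove correctness, and then bound the size and the running time.

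**Theorem 9.** *SparseSpanner returns a $t$-spanner.*

*Proof.* Let $u\in A_i$ and $v\in B_i$. By Observation 3 it suffices to show that $(u,v)$ is $t$-covered. By Observation 4 we may assume $e_i\notin E$. Then $e_i$ is regular, and its home $Q$ contains the ball of radius $t|uv|$ around $u$. If $(u,v)$ is local, step 3 covers it.

Otherwise $Q$ has a hole that meets the range of $e_i$, and $\rho(u)+\rho(v)\le t|uv|+2h$. Lemma 6 gives $h<\sqrt d\,|e_i|/\Lambda$, and so
$$2h<2h/g<|e_i|/(4\beta).$$
Thus every point $p\in V\cap Q$ with $\rho(p)\in J_i$ belongs to $S'$. Since steps 2 and 4 did not add $e_i$, the interval $J_i$ lies inside one band, and this band is not leading.

Rename the two points so that $\rho(u)\le\rho(v)$. Then
$$|e_i|/4\le|uv|/2\le\rho(v)\le t|uv|+2h\le2t|e_i|,$$
so $\rho(v)\in J_i$. If $\rho(u)\le\rho(v)/\beta$, case (a) of Lemma 7 applies. If not, then $\rho(u)\in J_i$ as well, and case (b) applies. ∎

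**Theorem 10.** *For suitable constants $\Lambda$ and $M$, SparseSpanner computes a $t$-spanner with at most $\mathrm{size}^*(t)+(1+\varepsilon)n$ edges in $O(n\log n)$ time and $O(n)$ space.*

*Proof.* Let $H$ be a sparsest $t$-spanner. The edges of $H$ within a region $S$ give a $t$-path to all local pairs of its cube. The regions are disjoint, so step 3 adds at most $\mathrm{size}^*(t)$ edges in total.

Each $J_i$ contains at most $\log_2(8t\beta)+1$ powers of two, so $e_i$ straddles for at most that many offsets. Together with Lemma 5, this bounds the number of split or straddling segments by
$$\big(d(8t+1)+\log_2(8t\beta)+1\big)\,m/\Lambda.$$
We fix $\Lambda$ so that this is at most $\varepsilon n/2$.

The remaining constants depend on $\Lambda$ but not on $M$. There are $O(n/M)$ close segments by Lemma 6. The applications of Lemma 7 add at most $n$ edges, plus $O(1)$ per hole. The segments $e_i$ that step 4 adds for one leading band have lengths within a constant factor of each other, and anchors within $3t|e_i|$ of $c$. By packing there are $O(1)$ of them. Altogether
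$$|E|\le\mathrm{size}^*(t)+n+\varepsilon n/2+O(n/M),$$
and a large constant $M$ gives the claimed size.

Testing whether $e_i$ is close takes $O(1)$ lookups in a balanced search tree of the marked cubes. The home of a regular $e_i$ is the larger of the marked cubes whose regions contain $a_i$ and $b_i$. Regions have constant size, so each exhaustive search takes constant time. The time and space bounds follow. ∎

Since $\mathrm{size}^*(t)\ge n-1$, rescaling $\varepsilon$ and solving inputs of constant size exactly gives a $(2+\varepsilon)$-approximation.

The edges to the hubs are the only substantial excess. They can be avoided in two situations.

**Theorem 11.** *A $(t+\varepsilon)$-spanner with at most $\mathrm{size}^*(t)+\varepsilon n$ edges can be computed in $O(n\log n)$ time and $O(n)$ space.*

*Proof.* Let $T=t+\varepsilon$ and $\eta=\varepsilon/(T+2)$, and require also $\Lambda\ge4\sqrt d/\eta$. Keep steps 1 and 2, and replace steps 3 and 4 as follows.

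For a plain cube $Q$, let $\pi$ map the points in the hole, if there is one, to $c$ and fix the points of $S$. A pair $(x,y)$ in the image of $\pi$ is a *demand* if the ball of radius $t|xy|$ around $x$ lies in $Q$, and either no hole meets this ball or $h\le\eta|xy|$. Add a smallest edge set on the image of $\pi$ that gives every demand a $(t+2\eta)$-path.

To bound the size, take the edges of a sparsest $t$-spanner $H$ that have home $Q$ and apply $\pi$ to them. The result is a feasible edge set. Indeed, a $t$-path of $H$ for a demand stays in $Q$. If it visits the hole, we replace the part from its first to its last vertex in the hole by $c$, which adds at most $2h\le2\eta|xy|$ to its length. Every edge of $H$ has one home, so the new step adds at most $\mathrm{size}^*(t)$ edges in total. Step 2 and the running time are bounded as before.

For the dilation, let $u\in A_i$ and $v\in B_i$, where $e_i$ is regular with home $Q$. If no hole meets the range of $e_i$, then $(u,v)$ is a demand.

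Otherwise $h\le\eta|e_i|/4\le|e_i|/8$, so at most one of $u,v$ lies in the hole. Put $x=\pi(u)$ and $y=\pi(v)$. Then $|xy|\ge|e_i|/4\ge h/\eta$. The ball of radius $t|xy|$ around $x$ lies within distance $|e_i|/4+h+t(3|e_i|/2+h)\le2t|e_i|$ of $a_i$, and hence in $Q$. So $(x,y)$ is a demand. Its path, together with a jump of length at most $h\le\eta|uv|/2$, is a route from $u$ to $v$ of $T$-cost at most
$$(t+2\eta)(|uv|+h)+Th\le(t+2\eta+T\eta)|uv|=T|uv|.$$
Observations 3 and 4 complete the proof. ∎

**Corollary 12.** *If the ratio of the largest to the smallest distance in $V$ is at most $\Phi\ge4$, then a $t$-spanner with at most $\mathrm{size}^*(t)+\varepsilon n$ edges can be computed in $O(n\log n)+n\,\Phi^{O(\log\log\Phi)}$ time.*

*Proof.* Replace step 4 by adding every regular $e_i$ whose range meets the hole of its home. All pairs not covered by a segment $e_i$ are then local. By packing, this adds $O(\log\Phi)$ edges per hole, so some $M=O(\log\Phi)$ suffices. The greedy $t$-spanner of $S$ is feasible in step 3 and has $O(M)$ edges. So the exhaustive search needs to try only $M^{O(M)}$ edge sets. ∎

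## 5 Making the spanner light

For the weight, regions with few points no longer suffice. A long chain of closely spaced points can carry a large part of the weight and matter at many scales at once. We therefore mark cubes according to length, and solve the regions by dynamic programming.

Let $T=t+\varepsilon$. Choose $\eta\in(0,\varepsilon/2]$ so small that, with $\tau=t(1+\eta)+\eta$,
$$\big(\tau(1+\eta)^2+\eta\big)(1+\eta)<T.\tag{1}$$
Let $G$ be the greedy $(1+\eta)$-spanner. We regard its edges as segments with arbitrary anchors.

Replace every edge of a lightest $t$-spanner by a $(1+\eta)$-path of $G$. This gives a $t(1+\eta)$-spanner $H\subseteq G$ with $w(H)\le(1+\eta)\,\mathrm{weight}^*(t)$. We use $H$ only in the analysis.

### 5.1 Marking by load

A marked cube $Q'$ *absorbs* an edge $e$ of $G$ if it contains the anchor of $e$ and $|e|\le s(Q')$. We process the cubes inside the root by increasing side. The *load* of a cube $Q$ is the sum of two terms:

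- the total length of the edges $e$ anchored in $Q$ with $|e|\le s(Q)$ that are not absorbed by a marked cube strictly inside $Q$;
- $M/2$ times the total side of the maximal marked cubes strictly inside $Q$.

We mark $Q$ if its load is at least $M\,s(Q)$. We also mark the root.

By Fact 2, only $O(1)$ edges anchored in a cube $Q$ are longer than $s(Q)/2$. We require $M$ to be at least this constant. A *box* of radius $r$ is a closed $\ell_\infty$-ball of radius $r$. Put $C=3^d2^{d+2}$.

**Lemma 13.** *There are $O(n)$ marked cubes, and they can be found in $O(n^2)$ time. Those other than the root have total side at most $2w(G)/M$. If $Q$ is marked and $X$ is a box of radius $r\le s(Q)$, then*

*(i) the holes of $Q$ of side at most $r$ that meet $X$ have total side at most $Cr$;*

*(ii) the edges of length at most $r$ that are anchored in $X\cap Q$ and not absorbed by a hole of $Q$ have total length at most $CMr$.*

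*Proof.* Every edge and every marked cube contributes to the load of at most one marked cube. Summing over the marked cubes other than the root gives $M\sum s(Q)\le w(G)+(M/2)\sum s(Q)$, which is the bound on the total side.

The load of any cube $Q$ consists of less than $Ms(Q)/2$ from each child, marked or not, and of the edges anchored in $Q$ with length in $(s(Q)/2,s(Q)]$. Hence every cube has load at most $2^dM\,s(Q)$. It also follows that a marked cube other than the root has two nonempty children or contains the anchor of such an edge. There are $O(n)$ such candidates, and the load of each can be computed in $O(n)$ time.

For (i) and (ii), cover $X\cap Q$ by at most $3^d$ cubes $Q'\subseteq Q$ whose side $s$ satisfies $r\le s<2r$. If $Q'$ is contained in a hole of $Q$, it contributes at most $s$ to (i) and nothing to (ii). Otherwise the holes and edges in question that it contains are counted in its load. It then contributes at most $2^{d+1}s$ to (i) and at most $2^dMs$ to (ii). ∎

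### 5.2 The graph of a region

Fix a power of two $\gamma\le1$ with $4t(T+1)C\sqrt d\,\gamma\le\eta$. For every marked cube $Q'$ other than the root, choose one point of $V$ in each nonempty subcube of side $\gamma s(Q')$. These points form the *net* of $Q'$.

Let $Q$ be marked. For $x$ in the region of $Q$, put $\pi(x)=x$. For $x$ in a hole $Q'$ of $Q$, let $\pi(x)$ be the net point of $Q'$ in the subcube of $x$. Then $|x\pi(x)|\le\sqrt d\,\gamma s(Q')$.

We define a multigraph $G_Q$ whose edges have lengths $\ell$ and costs. Its vertices are the points in the image of $\pi$, and its edges are of two kinds.

- Any two net points of the same hole are joined by a *net edge*, which has its Euclidean length and cost $0$.
- Every edge $e=xy$ of $G$ with home $Q$ gives an edge between $\pi(x)$ and $\pi(y)$ of length
$$\ell(e)=|xy|+T\,|x\pi(x)|+T\,|y\pi(y)|.$$
Its cost is $|e|$ if $e$ is regular, and $0$ otherwise.

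The graphs $G_Q$ have total size $O(n)$.

**Lemma 14.** *The graph $G_Q$ has treewidth $O(1)$.*

*Proof.* Contract the net of each hole to one vertex, and call the result $K$. Nets have constant size, so it suffices to bound the treewidth of $K$. We use the following standard criterion (see [18]). Suppose that for every vertex set $W$, the removal of some $z$ vertices leaves at most $(1-\alpha)|W|$ vertices of $W$ in each component. Then the treewidth is $O(z/\alpha)$.

Place the vertex of each hole at a point of $V$ in that hole. We may assume $|W|\ge2^{d+3}$, since otherwise we remove $W$ itself. Let $k=\lceil|W|/2^{d+2}\rceil$. Take a smallest box that contains at least $k$ vertices of $W$. Its radius $r$ satisfies $0<r\le s(Q)$. Write $X(a)$ for the concentric box of radius $a$.

Choose $r'$ uniformly at random in $(r,2r)$. The box $X(r')$ is a union of $2^d$ boxes of radius less than $r$. So it contains at least $k$ and at most $2^dk\le|W|/2$ vertices of $W$. Let $Z$ consist of the following vertices of $K$.

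1. The holes of side more than $r$ that meet $X(3r)$. They are disjoint, so there are $O(1)$ of them.
2. The holes $Q'$ of side at most $r$ whose concentric closed triple $3Q'$ meets the boundary of $X(r')$. Such a hole meets $X(3r)$, and it qualifies with probability at most $3s(Q')/r$. By Lemma 13(i), their expected number is $O(1)$.
3. One end of every edge of $G$ with home $Q$ that is longer than $r$ and has an endpoint in $X(2r)$. There are $O(1)$ of these by Fact 2.
4. One end of every edge $e$ of $G$ with home $Q$ that has length at most $r$, is not absorbed by a hole, and has exactly one endpoint in $X(r')$. Such an edge is anchored in $X(3r)$, and it qualifies with probability at most $|e|/r$. By Lemma 13(ii), their expected number is $O(M)$.

In items 2 and 4 we applied Lemma 13 to $3^d$ boxes of radius $r$ that cover $X(3r)$. Fix $r'$ so that $|Z|=O(M)$.

A hole that is not in $Z$ lies entirely inside or entirely outside $X(r')$. So an edge of $K-Z$ from the inside to the outside comes from an edge $e$ of $G$ with exactly one endpoint in $X(r')$. By item 3, $|e|\le r$. By item 4, a hole $Q'$ absorbs $e$. This hole is an end of the edge in $K$, so it is not in $Z$. It meets $X(3r)$, so $s(Q')\le r$ by item 1. But $3Q'$ contains $e$ and therefore meets the boundary of $X(r')$, which contradicts item 2.

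Hence $Z$ separates the inside from the outside, and the criterion applies with $\alpha=2^{-d-2}$. ∎

### 5.3 Solving a region

A subgraph $F$ of a multigraph $K$ with edge lengths is a *$\tau$-spanner of $K$* if $\delta_F\le\tau\,\delta_K$ for all pairs of vertices. It is enough to check this for the endpoints of the edges of $K$.

**Lemma 15.** *Let $K$ be a multigraph of size $N$ and constant treewidth, with positive lengths and nonnegative costs. In $N(\log N)^{O(1)}$ time we can compute a $(1+\eta)\tau$-spanner of $K$ that costs no more than the cheapest $\tau$-spanner of $K$.*

*Proof.* In linear time we can compute a rooted binary tree decomposition of constant width and depth $O(\log N)$ [6, 7]. Assign each edge to a node whose bag contains its endpoints. By attaching balanced trees of copies of bags, we may assume that each node has at most one edge and at most three children, and that the depth is $D=O(\log N)$. Let $X_i$ be the bag of node $i$, and define $\xi$ by $(1+\xi)^{2D+2}=1+\eta$.

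A *table* at $i$ gives every pair $x\ne y$ in $X_i$ a *permitted* value. The permitted values are $\infty$ and the numbers $(1+\xi)^k\delta_K(x,y)$, for integers $k\ge0$ with $(1+\xi)^k\le(1+\eta)\tau$. We regard a table as a weighted graph on $X_i$. A *state* of $i$ says whether the edge of $i$ is chosen, and specifies two tables $I_i$ and $O_i$. A node has $(\log N)^{O(1)}$ states. We impose three conditions.

1. $I_i(x,y)$ is at least the distance from $x$ to $y$ in the union of the tables $I_j$ of the children $j$ and, if it is chosen, the edge of $i$.
2. $O_i(x,y)$ is at least the distance from $x$ to $y$ in the union of $I_i$ and, unless $i$ is the root, the table $O$ of the parent.
3. If the edge $xy$ is assigned to $i$, then $O_i(x,y)$ is finite.

Each condition involves only a node and its neighbors. So dynamic programming finds a valid assignment of states whose chosen edges $F$ have least cost, within the stated time. The values $\delta_K(x,y)$ are computed beforehand by evaluating the first two conditions with equality, without rounding and with all edges chosen.

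By induction, first upwards and then downwards, every table entry is at least the corresponding distance in $F$. Condition 3 therefore makes $F$ a $(1+\eta)\tau$-spanner.

It remains to show that every $\tau$-spanner $F^*$ is the set of chosen edges of a valid assignment. Give each entry the smallest permitted value allowed by conditions 1 and 2. Let $F^*_i$ consist of the edges of $F^*$ assigned to the subtree of $i$. We make two claims for $x,y\in X_i$.

- If $F_i^*$ contains a shortest path of $F^*$ from $x$ to $y$, then $I_i(x,y)\le(1+\xi)^{\mathrm{height}(i)+1}\delta_{F^*}(x,y)$.
- In all cases, $O_i(x,y)\le(1+\xi)^{D+2+\mathrm{depth}(i)}\delta_{F^*}(x,y)$.

To prove them, cut the shortest path at its vertices in $X_i$. Each piece is again a shortest path of $F^*$. For the first claim, each piece is the edge of $i$, or lies in $F_j^*$ for a child $j$ and has its ends in $X_j$. For the second, each piece lies in $F^*_i$, or avoids $F_i^*$ and has its ends in the bag of the parent. Apply induction to the pieces. Rounding up to a permitted value loses one more factor $1+\xi$. A suitable finite value exists because $\delta_K\le\delta_{F^*}\le\tau\delta_K$ and the exponent never exceeds $2D+2$.

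The second claim implies condition 3. ∎

### 5.4 The complete algorithm

**Algorithm** LightSpanner$(V,t)$

1. Compute $G$. Choose the shift for which the split edges have least total length, and mark cubes by load.
2. Let $E$ consist of the split edges, the close edges and a complete graph on every net.
3. For every marked cube $Q$, apply Lemma 15 to $G_Q$. Add to $E$ the edges of $G$ that correspond to edges of the resulting subgraph $F_Q$.
4. Return $E$.

**Theorem 16.** *For suitable constants $\Lambda$ and $M$, LightSpanner computes a $(t+\varepsilon)$-spanner of weight at most $(1+\varepsilon)\,\mathrm{weight}^*(t)$ in $O(n^2\log n)$ time.*

*Proof.* We first bound the weight of step 2. By Lemma 5 and Fact 2, we can fix $\Lambda$ so that the split edges weigh at most $\eta\,w(\mathrm{MST})/2$. By Lemma 6, the close edges and the net edges due to a marked cube $Q'$ weigh $O(s(Q'))$, with a constant that does not depend on $M$. By Lemma 13, we can then fix $M$ so that these weigh at most $\eta\,w(\mathrm{MST})/2$ in total.

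For step 3, let $H_Q\subseteq G_Q$ consist of the edges that come from $H$ and the edges of cost $0$. We claim that $H_Q$ is a $\tau$-spanner of $G_Q$. Only regular edges $e=uv$ with home $Q$ need to be checked.

The graph $H$ has a path from $u$ to $v$ of length at most $t(1+\eta)|e|$. This path lies in the range of $e$, and hence in $Q$. Walk along it. On reaching a vertex $x$ in a hole $Q'$, skip to the last vertex $y$ of the path in $Q'$, using the net edge $\pi(x)\pi(y)$ if $\pi(x)\ne\pi(y)$. This gives a walk in $H_Q$ from $\pi(u)$ to $\pi(v)$.

Each hole is used at most once, and adds at most $2(T+1)\sqrt d\,\gamma s(Q')$ to the length. By Lemma 6, and Lemma 13(i) with $r=2t|e|$, the holes used have total side at most $2tC|e|$. By the choice of $\gamma$ they add at most $\eta|e|$. So the walk has length at most $\tau|e|\le\tau\ell(e)$, which proves the claim.

Thus $F_Q$ costs no more than $H_Q$. Each edge of $H$ has one home, so step 3 adds weight at most $w(H)$. In total,
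$$w(E)\le(1+2\eta)\,\mathrm{weight}^*(t)\le(1+\varepsilon)\,\mathrm{weight}^*(t).$$

We turn to the dilation. We show that the endpoints of every edge $e=xy$ of $G$ are joined by a route of $T$-cost less than $T|e|/(1+\eta)$. If $e$ is not regular, then $e\in E$ is itself such a route.

Otherwise let $Q$ be its home. A hole that contains $x$ or $y$ has side less than $|e|/\Lambda$, so $\ell(e)\le(1+\eta)|e|$. The graph $F_Q$ has a path from $\pi(x)$ to $\pi(y)$ of length at most $(1+\eta)\tau\ell(e)$. Every edge $f$ of this path yields a route of $T$-cost exactly $\ell(f)$: a net edge belongs to $E$, and any other edge is an edge of $E$ with a jump at each end. The jumps from $x$ to $\pi(x)$ and from $\pi(y)$ to $y$ cost $\ell(e)-|e|\le\eta|e|$. The total is at most $(\tau(1+\eta)^2+\eta)|e|$, which is small enough by (1).

For arbitrary $u\ne v$, concatenate these routes along a $(1+\eta)$-path of $G$. The result has $T$-cost less than $T|uv|$, so it cannot consist of jumps only. Observation 3 now shows that $E$ is a $T$-spanner.

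Computing $G$ takes $O(n^2\log n)$ time. The marks, the nets and the graphs $G_Q$ take $O(n^2)$ time. By Lemmas 14 and 15, step 3 takes $n(\log n)^{O(1)}$ time. ∎

For most values of $t$, neither scheme needs the extra dilation.

**Corollary 17.** *Fix $1<t_0<t_1$ and $\varepsilon,\alpha>0$. For each of the two measures there is an algorithm that returns a $t$-spanner for every $t\in[t_0,t_1]$, within the time bound of Theorem 11 or 16 respectively. For every $V$, its cost is at most $1+\varepsilon$ times the optimum for all $t$ outside a set of Lebesgue measure at most $\alpha$.*

*Proof.* Run the scheme with dilation $t-\zeta$ and accuracy $\zeta$, for a small constant $\zeta\le(t_0-1)/2$. The output is a $t$-spanner. Its cost is at most $(1+2\zeta)\exp f(t-\zeta)$, where $f(t)$ is the logarithm of the optimal cost.

The function $f$ is nonincreasing. By Fact 2, it varies on $[(1+t_0)/2,\,t_1]$ by at most a constant $B$ that does not depend on $V$. Hence
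$$\int_{t_0}^{t_1}\big(f(t-\zeta)-f(t)\big)\,dt\le\zeta B.$$
By Markov's inequality, the integrand exceeds $\sqrt\zeta$ only on a set of measure at most $\sqrt\zeta\,B$. Choosing $\zeta$ small enough proves the claim. ∎

## 6 Conclusion

For fixed dilation and dimension, the sparsest $t$-spanner can be approximated within a factor $2+\varepsilon$ in $O(n\log n)$ time and linear space. An arbitrarily small increase in dilation gives approximation schemes for the number of edges and for the weight. Both rest on one framework, which pays for the few pairs near the cuts of a shifted quadtree and solves the regions separately.

We have not determined whether the factor $2$ can be improved at exact dilation when the spread is unbounded. Nor do we obtain a ratio independent of $t$ for the weight at every exact dilation. Our constants are far too large for an implementation, and the main problem we leave open is to achieve similar guarantees in time polynomial in $1/(t-1)$.
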